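\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks=false]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\tG}{\widetilde G}
\newcommand{\SO}{\mathrm{SO}(3)}
\newcommand{\so}{\mathfrak{so}(3)}
\DeclareMathOperator{\Ad}{Ad}
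\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title[Stable right-angled Artin groups]{The Hilbert-Schmidt stable right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a right-angled Artin group is Hilbert-Schmidt stable if and only if its defining graph is chordal. The same condition characterizes flexible Hilbert-Schmidt stability and W$^*$-tracial stability. The proof also yields hyperbolic right-angled Coxeter groups which are not flexibly Hilbert-Schmidt stable.
\end{abstract}

\maketitle

\section{Introduction and statement of main results}

Suppose that a unitary matrix is attached to each vertex of a finite simple graph $\cG$, and that matrices at adjacent vertices almost commute in the normalized Hilbert-Schmidt norm $\|\cdot\|_2$. Is there a perturbation, small independently of the dimension, after which they commute exactly? This is a question about the \emph{right-angled Artin group} $A(\cG)$. Recall that the \emph{graph product} of groups $(\Gamma_v)_{v\in\cG}$ is the quotient of their free product in which $\Gamma_v$ and $\Gamma_w$ commute whenever $v$ and $w$ are adjacent. The group $A(\cG)$ is obtained by taking $\Gamma_v=\Z$ for all $v$. In this article we determine the graphs for which the answer is positive. There are three standard ways to make the question precise.

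\begin{definition}[\cite{HS17,BL18}]\label{def}
Let $\Gamma$ be a countable group. An \emph{asymptotic homomorphism} is a sequence of maps $\varphi_k:\Gamma\to \mathrm U(d_k)$ with $\|\varphi_k(gh)-\varphi_k(g)\varphi_k(h)\|_2\to0$ for all $g,h\in\Gamma$. We call it \emph{correctable} if there are homomorphisms $\rho_k:\Gamma\to\mathrm U(D_k)$, with $D_k\geq d_k$ and $D_k/d_k\to1$, such that
\[
\|\varphi_k(g)-v_k\rho_k(g)v_k^*\|_2\to0\quad\text{for every }g\in\Gamma,
\]
where $v_k:\C^{D_k}\to\C^{d_k}$ is the coordinate projection. The group $\Gamma$ is
\begin{enumerate}
\item \emph{flexibly HS-stable} if all its asymptotic homomorphisms are correctable,
\item \emph{HS-stable} if they are all correctable with $D_k=d_k$, and
\item \emph{W$^*$-tracially stable} if every homomorphism into the unitary group of an ultraproduct $\prod_\omega M_k$ of tracial von Neumann algebras comes from a sequence of homomorphisms $\Gamma\to\mathcal U(M_k)$.
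\end{enumerate}
\end{definition}

We have (3)$\Rightarrow$(2)$\Rightarrow$(1), and all three properties pass to retracts.

The problem of deciding which graph products are stable was taken up by Atkinson \cite{At18}. He proved stability of $A(\cG)$ for a class of graphs containing all trees and complete graphs. Ioana and Spaas found the first unstable example. They showed that $\bF_2\times\bF_2$, which corresponds to the cycle $C_4$, is not W$^*$-tracially stable \cite[Theorem~E]{IS19}. Ioana later proved that this group is not even flexibly HS-stable \cite{Io21}. In the positive direction, Spaas \cite{Sp26} recently established HS-stability of $A(\cG)$ whenever $\cG$ is \emph{chordal}, that is, has no induced cycle of length at least $4$. This strengthened a result of Fournier-Facio and Willett \cite{FW26}.

These results leave open every non-chordal graph without an induced square, beginning with the pentagon. The arguments of \cite{IS19,Io21} rest on a pair of commuting non-amenable subgroups, and the remaining groups contain no such pair. Our first main result completes the classification.

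\begin{main}\label{A}
For a finite simple graph $\cG$, the following are equivalent:
\begin{enumerate}
\item $\cG$ is chordal.
\item $A(\cG)$ is W$^*$-tracially stable.
\item $A(\cG)$ is HS-stable.
\item $A(\cG)$ is flexibly HS-stable.
\end{enumerate}
\end{main}

By a theorem of Droms \cite{Dr87}, the stable right-angled Artin groups are therefore exactly the coherent ones. The new implication (4)$\Rightarrow$(1) follows from our second main result, which allows the vertex groups to be finite.

\begin{main}\label{B}
For every $n\geq5$ there is an integer $q_n$ with the following property. Let $\Gamma_1,\dots,\Gamma_n$ be countable groups whose abelianizations have at least $q_n$ elements. Then their graph product over the cycle $C_n$ is not flexibly HS-stable.

Moreover, it has a non-correctable asymptotic homomorphism which is asymptotically multiplicative in the operator norm.
\end{main}

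\begin{remark}
When the $\Gamma_i$ are finite, the graph product is a uniform lattice in a Fuchsian building. It is hyperbolic and residually finite, and it acts geometrically on a CAT(0) square complex. Taking $\Gamma_i=(\Z/2)^r$ with $r$ large gives a hyperbolic right-angled Coxeter group. To our knowledge, these are the first cubulated hyperbolic groups shown not to be flexibly HS-stable. They have the Haagerup property, so the obstructions of \cite{BL18,ISW20}, which come from property (T) and its variants, do not apply.
\end{remark}

The classification extends to a larger family of graph products.

\begin{mcor}\label{C}
Theorem~\ref{A} remains true if $A(\cG)$ is replaced by any graph product over $\cG$ of countable, amenable, W$^*$-tracially stable groups with infinite abelianizations.
\end{mcor}

Ioana and Spaas proved that two commuting separable subalgebras of a tracial ultraproduct lift to commuting subalgebras as soon as one of them is amenable \cite[Proposition~C]{IS19}. For families of subalgebras, even commutativity of every member is not enough.

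\begin{mcor}\label{D}
A finite simple graph $\cG$ is chordal if and only if the following holds. Whenever $(P_v)_{v\in\cG}$ are separable abelian von Neumann subalgebras of an ultraproduct $\prod_\omega\mathbb M_{d_k}(\C)$ which commute along the edges of $\cG$, there are $*$-subalgebras $P_{v,k}\subset\mathbb M_{d_k}(\C)$ which commute along the edges of $\cG$ and satisfy $P_v\subset\prod_\omega P_{v,k}$.
\end{mcor}

\begin{remark}
The proof of Theorem~\ref{B} starts from a homomorphism of a building lattice into $\SO$ with an infinitesimal deformation that is obstructed at second order. We follow this deformation for time $t/s$ and apply the representation of spin $s$. This moves the generators by about $t$ and violates the relations by about $t^2/s$. A spectral gap argument then shows that every nearby representation is accounted for by a family of perturbations whose dimension does not depend on $s$. Within this family the obstruction persists.

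Several ingredients have precedents. Almost intertwiners were treated as almost invariant vectors in \cite{BL18}, and obstructions from second cohomology were used in \cite{ISW20}. Asymptotic representations were produced by quantization in \cite{CP20}. Large irreducible representations were used as quantum expanders in \cite{Har07}. Our argument uses that $D_k/d_k\to1$, and so makes no claim about the local lifting property, which fails for $C^*(\bF_2\times\bF_2)$ \cite{Io26,Ro26}.
\end{remark}

\subsection*{Structure of the paper}
Section~2 collects background on buildings, cohomology and $\SO$. Section~3 constructs the homomorphism into $\SO$. Section~4 builds the asymptotic homomorphisms and shows that they are not correctable. The main results are deduced in Section~5.

\section{Preliminaries}

Throughout, $\omega$ is a free ultrafilter on $\mathbb N$, $\tau$ is the normalized trace, and $[N]=\{1,\dots,N\}$. For rectangular matrices we put $\langle\xi,\eta\rangle=\tau(\xi\eta^*)$ and $\|\xi\|_2=\langle\xi,\xi\rangle^{1/2}$.

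\subsection{Graph products over cycles}
Let $n\geq5$ and identify the vertices of $C_n$ with $\Z/n$. Two vertices are \emph{distant} if they are distinct and not adjacent. Put $\lk(i)=\{i-1,i+1\}$ and $\st(i)=\{i-1,i,i+1\}$.

Let $G$ be the graph product over $C_n$ of non-trivial finite groups $A_i$. For $J\subset\Z/n$, let $G_J$ be the subgroup generated by the $A_i$ with $i\in J$. The \emph{building} of $G$ is the contractible polygonal complex with one $n$-gon for each $g\in G$, one edge for each coset $gA_i$, and one vertex for each coset $gA_iA_{i+1}$. We write $\Gamma_{m,q}$ for the graph product of $m$ copies of $\Z/q$ over $C_m$, and $I_{m,q}$ for its building.

\begin{theorem}[{\cite[Proposition 2.2.1]{Bo97}, \cite[Theorem 1.1]{Ha06}}]\label{haglund}
Let $m\geq6$ and $q\geq2$. Every connected, simply connected complex of embedded $m$-gons whose vertex links are complete bipartite graphs $K_{q,q}$ is isomorphic to $I_{m,q}$. Every uniform lattice in $\operatorname{Aut}(I_{m,q})$ has a conjugate which shares a finite index subgroup with $\Gamma_{m,q}$.
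\end{theorem}

\subsection{Cohomology}\label{sscoh}
Let $P_i$, $i\in\Z/n$, be orthogonal projections on a Hilbert space $\cH$ such that $P_i$ commutes with $P_{i+1}$. Put $Q_i=1-P_i$. A \emph{cocycle} is a tuple $c=(c_i)$ with
\[
c_i\in Q_i\cH\quad\text{and}\quad Q_{i+1}c_i=Q_ic_{i+1}\quad\text{for all }i.
\]
A \emph{coboundary} is a tuple of the form $(Q_iz)$ with $z\in\cH$. A cocycle is orthogonal to all coboundaries exactly when $\sum_ic_i=0$.

If $\cH$ is a unitary representation of $G$, then $P_i$ always denotes the average over $A_i$. In this case our cocycles and coboundaries correspond to the usual ones, by letting $c(a)=c_i-ac_i$ for $a\in A_i$.

The second part of the next lemma is a form of Garland's method \cite{Ga73,DJ02}.

\begin{lemma}\label{garland}
The following hold:
\begin{enumerate}
\item Let $F\in\cH$ and $c_i\in Q_i\cH$ for $1\leq i\leq n$, and put $c_{n+1}=c_1-Q_1F$. Assume that $Q_{i+1}c_i=Q_ic_{i+1}$ for $1\leq i\leq n$. Then there are $z\in\cH$ and $e_i\in P_i\cH$ such that $\sum_ie_i=-F$ and $c_i=Q_i(z+e_1+\dots+e_i)$ for $1\leq i\leq n$.
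\item If $\|P_iP_j\|\leq1/n$ for all distant $i,j$, then every cocycle is a coboundary.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $z_i=c_i+P_ic_{i+1}$ for $1\leq i\leq n$, and $z=z_0=z_n+F$. Then $Q_iz_i=c_i=Q_iz_{i-1}$, so we can take $e_i=z_i-z_{i-1}$.

(2) Write a cocycle $c$ as in (1) with $F=0$. It suffices to find $w_i\in P_iP_{i+1}\cH$, $i\in\Z/n$, with $e_i=w_i-w_{i-1}$, since then $c_i=Q_i(z-w_0)$. As $i-1$ and $i+1$ are distant, the map $(w_i)\mapsto(w_i-w_{i-1})$ is bounded below and has closed range. We may therefore assume that $(e_i)$ is orthogonal to this range. This means that $P_iP_{i+1}e_i=P_iP_{i+1}e_{i+1}$, and hence $\langle e_i,e_{i+1}\rangle\geq0$. Thus
\[
0=\Big\|\sum_ie_i\Big\|^2\geq\Big(1-\frac{n-3}{n}\Big)\sum_i\|e_i\|^2,
\]
and all $e_i$ vanish.
\end{proof}

If a group $\Lambda$ acts on a real Lie algebra $\mathfrak g$, then each $b\in H^1(\Lambda,\mathfrak g)$ has a square $[b\cup b]\in H^2(\Lambda,\mathfrak g)$, formed from the cup product and the bracket. Restriction to a finite index subgroup is injective on cohomology. Both restriction and Shapiro's isomorphism respect squares (see \cite{Br82}).

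If $\Lambda$ acts properly on a contractible polygonal complex, then its cohomology is computed by equivariant cellular cochains. Suppose that a representative of $b$ takes the successive values $e_1,\dots,e_n$ around a polygon. By triangulating, one sees that $[b\cup b]$ is represented by the cochain with value $\sum_{i<j}[e_i,e_j]$ on that polygon. In particular, a class $b\in H^1(G,\mathfrak g)$ is given by elements $b_i\in\mathfrak g^{A_i}$ with $\sum_ib_i=0$, and
\begin{equation}\label{square}
[b\cup b]=0\quad\Longleftrightarrow\quad\sum_{i<j}[b_i,b_j]\in\sum_i\mathfrak g^{A_i}.
\end{equation}

\subsection{Representations of $\SO$}\label{ssquant}
Let $(\pi_l,V_l)$ be the representation of $\SO$ on homogeneous harmonic polynomials of degree $l$, with the norm of $L^2(S^2)$. Let $V_l^\R$ be its real form. We identify $V_1^\R=\R^3$ with $\so$, so that the bracket is the cross product. Recall that $\End V_s\cong\bigoplus_{l=0}^{2s}V_l$.

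Let $J_1,J_2,J_3$ be the images of the standard basis of $\R^3$ under $-\mathrm i\,d\pi_s$. For a polynomial $f$, let $T_sf\in\End V_s$ be $\mathrm i$ times the symmetrized value of $f$ at $(J_1/s,J_2/s,J_3/s)$. The map $T_s$ is equivariant and sends real polynomials to skew-adjoint operators. The operators $J_\alpha/s$ are contractions, and their commutators have norm at most $1/s$. Hence, for fixed $l_0$, all $f,g\in\bigoplus_{l\leq l_0}V_l$ and all $a,a'\in\R^3$,
\begin{equation}\label{quant}
\|T_sf\|\leq C\|f\|,\qquad\|[T_sf,T_sg]\|\leq\frac Cs\|f\|\|g\|,\qquad[T_sa,T_sa']=\frac1sT_s(a\times a').
\end{equation}
Moreover, $\|T_sf\|_2\to\|f\|$ as $s\to\infty$. Indeed, any limiting joint distribution of the $J_\alpha/s$ is a rotation invariant probability measure on $S^2$. So for $l\leq l_0$ and large $s$, the space $T_sV_l$ is the spin $l$ summand of $\End V_s$. On these summands, the operator norm is at most a fixed multiple of $\|\cdot\|_2$.

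\subsection{Quaternion lattices}\label{ssquat}
Let $p\equiv1\pmod 4$ be prime. There are $p+1$ integer quaternions of norm $p$ with odd positive real part. Let $S_p\subset\SO\cap\mathrm{GL}_3(\Z[1/p])$ be the symmetric set of rotations that they define. We use two facts.

First, let $\Sigma$ be the group generated by the sets $S_p$ for finitely many such primes. Its Cayley graph is the $1$-skeleton of a product of $(p+1)$-regular trees, one for each prime. The edges $\{g,g\gamma\}$ with $\gamma\in S_p$ point along the tree of $p$ (see \cite{Mo95,JL00}).

Second, by Lubotzky, Phillips and Sarnak \cite{LPS86},
\begin{equation}\label{LPS}
\Big\|\frac1{p+1}\sum_{\gamma\in S_p}\pi_l(\gamma)\Big\|\leq\lambda_p:=\frac{2\sqrt p}{p+1}\quad\text{for every }l\geq1.
\end{equation}

\section{An obstructed deformation with spectral gap}

In this section we prove the following result.

\begin{theorem}\label{lattice}
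Let $m\geq8$ be even. Then there are $q\geq2$, a torsion-free finite index subgroup $\Lambda_0<\Gamma_{m,q}$ and a homomorphism $\phi:\Lambda_0\to\SO$ with the following properties, where $\Lambda_0$ acts on $\so$ and $V_l$ through $\phi$:
\begin{enumerate}
\item There is $b\in H^1(\Lambda_0,\so)$ with $[b\cup b]\neq0$.
\item For every finite index subgroup $\Lambda<\Lambda_0$ there is $l_0$ such that $\|P_iP_j\|\leq m^{-2}$ on $\Ind_\Lambda^{\Gamma_{m,q}}V_l$, for all $l>l_0$ and all distant $i,j$.
\end{enumerate}
\end{theorem}

\subsection{An arithmetic system of polygons}
An \emph{$m$-gonal system} is a set $Y$ with equivalence relations $\sim_i$, $i\in\Z/m$, whose classes are finite and are called \emph{$i$-panels}. We require that within each class of the relation generated by $\sim_i$ and $\sim_{i+1}$, every $i$-panel meets every $(i+1)$-panel exactly once. Take an $m$-gon for each point of $Y$, and identify the $i$-th sides of the polygons in each $i$-panel. This gives a complex $|Y|$ whose vertex links are complete bipartite graphs.

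To each distant pair $\{i,j\}$ in $\Z/m$, assign a different prime $p=p_{ij}\equiv1\pmod4$ with $\lambda_p<m^{-6}$. Let $\mathbf T_{ij}$ be the corresponding tree. As in Section~\ref{ssquat}, the vertex set of $\prod\mathbf T_{ij}$ is a group $\Sigma<\SO$. Color the vertices of $\mathbf T_{ij}$ alternately by $i$ and $j$. The subgroup $\Sigma_0<\Sigma$ preserving all colors has finite index and acts freely on the cells of $\prod\mathbf T_{ij}$.

Let $Y$ be the set of top-dimensional cubes of this product. Thus $y\in Y$ consists of one edge in each tree. Let $y(i)$ be the face of $y$ obtained by replacing, for every $j$ distant from $i$, the edge in $\mathbf T_{ij}$ by its endpoint of color $i$. Write $y\sim_iy'$ if $y(i)=y'(i)$, and identify the $i$-panel of $y$ with $y(i)$. The relations $\sim_i$ and $\sim_{i+1}$ involve disjoint sets of trees, so $Y$ is an $m$-gonal system.

For a cell $e$ of the product, let $L_e\subset\R^3$ be the sum of the lattices $g\Z^3$ over the vertices $g$ of $e$. Then
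\begin{equation}\label{sums}
L_{y(i)}+L_{y(j)}=L_y\quad\text{whenever }i\neq j.
\end{equation}
This can be checked one prime at a time. If $p$ is one of the chosen primes, then $g\Z_p^3$ depends only on the coordinate of $g$ in the tree of $p$. In that tree, $y(i)$ and $y(j)$ together contain both endpoints of the edge of $y$. For any other prime, $g\Z_p^3=\Z_p^3$.

\subsection{Labels with zero sum}
Put $I=\{1,3,5,7\}$. The next lemma supplies the values of the cocycle $b$.

\begin{lemma}\label{labels}
There are an integer $N$, lists $a_{y(i)}:[N]\to\R^3$ depending only on the panel $y(i)$, and permutations $\pi_{y,i}$ of $[N]$, for $y\in Y$ and $i\in I$, such that:
\begin{enumerate}
\item $a_{\gamma y(i)}=\gamma a_{y(i)}$ and $\pi_{\gamma y,i}=\pi_{y,i}$ for all $\gamma\in\Sigma_0$.
\item For all $y\in Y$ and $t\in[N]$, the tuple $(a_{y(i)}(\pi_{y,i}(t)))_{i\in I}$ has sum zero.
\item For each $y$, the tuples with $t=1,2,3$ are $(a,0,-a,0)$, $(0,a',0,-a')$ and $(0,0,0,0)$, for some linearly independent $a,a'$.
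\end{enumerate}
\end{lemma}

\begin{proof}
All measures below are positive and finitely supported, with rational weights. We will attach a measure $\mu_e$ on $L_e$ to each panel $e$, equivariantly. For each of the finitely many orbit representatives $y$, we will then construct a measure $\nu$ on tuples with sum zero. Its marginals will agree with the $\mu_{y(i)}$ away from $0$, and it will charge two tuples of the first two forms in (3).

This suffices. By adding positive mass at the zero tuple, we can give all the measures $\nu$ the same total mass. Their marginals then depend only on the panels. Clearing denominators turns the measures into lists, and we extend by equivariance, using that the action is free.

Choose a positive integer $\kappa$ with $\kappa L_y\subset L_{y(i)}$ for all $y$ and $i$. Let $B_R$ be the closed ball of radius $R$ in $\R^3$. For large $R$, let $\mu_e^R$ be the probability measure on $L_e\cap B_R$ which gives equal mass to the cosets of $\kappa L_e$ and is uniform within each coset. It is symmetric, and its atoms are all $(1+o(1))/|L_e\cap B_R|$ as $R\to\infty$. Put $R_j=(11/20)^jR$ and
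\begin{equation}\label{mue}
\mu_e=\mu_e^{R_0}+\eps^2\mu_e^{R_1}+\eps\,\mu_e^{R_2}.
\end{equation}
Here $\eps>0$ is a small rational number and $R$ is large in terms of $\eps$. Implied constants will not depend on $\eps$ or $R$.

Fix $y$, and write $L_i=L_{y(i)}$, $\mu_i=\mu_{y(i)}$ and $L=\kappa L_y$. Call a measure on $L_i$ \emph{balanced} if it gives equal mass to the cosets of $L$. The three summands of $\mu_i$ are balanced. We build $\nu$ in four steps. Coordinates which are not mentioned are $0$, and we disregard their contribution to the marginals.

\emph{Step 1: the bulk.} Let $U\ni0$ be a set of representatives for the group of zero-sum tuples in $\prod_iL_i$, modulo the zero-sum tuples in $L^4$. By \eqref{sums}, the $i$-th coordinates of the elements of $U$ are equidistributed in $L_i/L$. Let $D$ bound the lengths of all these coordinates, and put $\Omega=L\cap B_{R-D}$. For each $u\in U$ and $a\in\Omega$, give the tuple $u+(a,-a,a,-a)$ the weight
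\[
w=\frac{1-\eps^3}{|U||\Omega|}.
\]
The $i$-th marginal is balanced and supported in $B_R$, and its atoms are at most $(1-\eps^3)/([L_i:L]\,|\Omega|)$. For large $R$ it is therefore dominated by the first summand of $\mu_i$. The remainder $\lambda_i^0$ of this summand is balanced and has mass $\eps^3$.

\emph{Step 2: moving the remainder inward.} Order $I$ cyclically, and let $i',i''$ be the two indices following $i$. Let $U_i$ be the group of zero-sum triples in $L_i/L\times L_{i'}/L\times L_{i''}/L$. By \eqref{sums}, it surjects onto each factor.

Let $j\in\{0,1\}$, and suppose that balanced remainders $\lambda_i^j$ on $B_{R_j}$, of common mass $m_j$, have been defined. For each $i$, choose a uniform random triple of cosets in $U_i$. Choose $a$ in the first coset according to $\lambda_i^j$. Choose $a'$ uniformly among the points of the second coset within distance $R_j/20$ of $-a/2$, and put $a''=-a-a'$. Add to $\nu$ the distribution of $(a,a',a'')$, placed in the coordinates $i,i',i''$ and scaled to mass $m_j$.

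The vectors $a$ account exactly for $\lambda_i^j$. The vectors $a'$ and $a''$ lie in $B_{R_{j+1}}$. In each coordinate they contribute a balanced measure of mass $2m_j$ with atoms $O(m_jR^{-3})$. Since $m_0=\eps^3$ and $m_1\leq\eps^2$, this measure is dominated by the next summand of \eqref{mue} when $\eps$ is small. Let $\lambda_i^{j+1}$ be the remainder of that summand.

\emph{Step 3: the last remainder.} The measures $\lambda_i^2$ are balanced, have a common mass $m_2$, and have atoms $O(\eps R^{-3})$. For each $i$, choose a uniform random triple in $U_i$. Choose $a,a',a''$ independently in these cosets according to $\lambda_i^2,\lambda_{i'}^2,\lambda_{i''}^2$, and put $-(a+a'+a'')$ in the fourth coordinate. Add this distribution to $\nu$ with mass $m_2/3$.

Every index belongs to three of the four triples, so all of $\mu_i$ is now accounted for. The fourth coordinates create an excess. It is supported on $L\cap B_{3R_2}$, which lies in $\Omega$ because $3(11/20)^2<1$. Conditioning on $a'$ and $a''$ shows that its atoms are $O(\eps R^{-3})$. For small $\eps$ they are at most $w/4$.

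\emph{Step 4: removing the excess.} Delete the contribution of $u=0$ in Step~1, and then average $\nu$ with its image under negation. Away from $0$, the $i$-th marginal is now $\mu_i-h_i$. Here $h_i$ is a symmetric function supported on $\Omega$, where it satisfies $3w/4\leq h_i\leq w$. For $i<j$ in $I$ and $a\in\Omega\setminus\{0\}$, add the tuple with $a$ in coordinate $i$ and $-a$ in coordinate $j$, with weight
\[
\frac{h_i(a)+h_j(a)}2-\frac16\sum_{k\in I}h_k(a)\ \geq\ \frac w{12}.
\]
The weights of the three pairs containing $i$ add up to $h_i(a)$. So the marginals are correct, and $\nu$ charges the tuples required in (3).
\end{proof}

\subsection{Proof of Theorem~\ref{lattice}}
For odd $i\notin I$, put $a_{y(i)}=0$ and $\pi_{y,i}=\mathrm{id}$. For odd $i$, let $\pi^1_{y,i}=\pi_{y,i}$. Let $\pi^2_{y,i}=\pi_{y,i}\circ(1\,2)$ if $i\in\{3,7\}$, and $\pi^2_{y,i}=\pi_{y,i}$ otherwise. Given positive integers $r_i$, consider
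\[
Z=Y\times[N]\times[2]\times\prod_{i\in\Z/m}[r_i].
\]
Declare $(y,t,\alpha,u)\sim_i(y',t',\alpha',u')$ if $y\sim_iy'$, if $u_j=u_j'$ for all $j\neq i$, and if
\[
\pi^\alpha_{y,i}(t)=\pi^{\alpha'}_{y',i}(t')\quad\text{when $i$ is odd},\qquad\alpha=\alpha'\quad\text{when $i$ is even}.
\]
This is an $m$-gonal system. Indeed, two panels of consecutive types in a common class determine $y$ and $u$. The even one then determines $\alpha$, and the odd one determines $t$. Each panel of $Z$ maps onto a panel of $Y$ with fibers of constant size, equal to $2r_i$ for odd $i$ and $Nr_i$ for even $i$. Choose the $r_i$ so that all panels of $Z$ have the same size $q$.

The group $\Sigma_0$ acts freely and cocompactly on $|Z|$ through the first coordinate. Let $\Pi$ be the fundamental group of a component of $\Sigma_0\backslash|Z|$. By Theorem~\ref{haglund}, we can identify the universal cover of this component with $I_{m,q}$ so that $\Lambda_0=\Pi\cap\Gamma_{m,q}$ has finite index in both groups. It is torsion-free, because it acts freely on $I_{m,q}$. We also obtain a homomorphism $\phi:\Pi\to\Sigma_0$ and a $\phi$-equivariant covering of a component of $|Z|$ by $I_{m,q}$. The numbering of the sides of one polygon determines that of all others. So after applying a symmetry of $C_m$, we may assume that the covering preserves the numbering.

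\emph{Proof of (1).} Define a $1$-cochain $b$ on $|Z|$ as follows. On the $i$-th side of the polygon $(y,t,\alpha,u)$, it takes the value $a_{y(i)}(\pi^\alpha_{y,i}(t))$ if $i$ is odd, and $0$ if $i$ is even. It is well defined and equivariant.

For $\alpha=2$ and $t=1,2$, its values on the sides in $I$ are $(a,a',-a,-a')$ and $(0,0,0,0)$. On every other polygon they form one of the tuples of Lemma~\ref{labels}. Thus $b$ is a cocycle. Fix $y$ and $u$, put $(n_1,n_2,n_3)=(1,1,-2)$, and consider the $2$-chain
\[
\sum_{t=1}^3n_t\big((y,t,2,u)-(y,t,1,u)\big).
\]
Its even sides cancel because $\sum_tn_t=0$, and its odd sides cancel because $n_1=n_2$. Hence it is a cycle, and every component of $|Z|$ contains such a cycle.

Now evaluate the cochain representing $[b\cup b]$ from Section~\ref{sscoh}. It takes the value $2\,a\times a'\neq0$ on $(y,1,2,u)$ and vanishes on the other five polygons. So it is not a coboundary on any component of $|Z|$. Since $\Pi$-equivariant cochains on $I_{m,q}$ descend to such a component, $[b\cup b]\neq0$ in $H^2(\Pi,\so)$. The same then holds on the finite index subgroup $\Lambda_0$.

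\emph{Proof of (2).} We use the multiplicity argument of Sarnak and Xue \cite{SX91}. The polygons of $I_{m,q}$ are indexed by $\Gamma_{m,q}$, so we have a $\phi$-equivariant map $\Gamma_{m,q}\to Z\to Y$. It sends the uniform measure on each coset $gA_i$ to the uniform measure on an $i$-panel.

Fix distant $i,j$ and put $p=p_{ij}$. For $g\in\Gamma_{m,q}$, we select a vertex $o(g)\in\Sigma$ of the corresponding cube. We choose color $j$ in all trees where this color occurs, color $i$ in the other trees where color $i$ occurs, and a fixed color in each remaining tree. Then $o(\lambda g)=\phi(\lambda)o(g)$ for $\lambda\in\Lambda_0$.

Let $h$ be a product of $2k$ independent uniform elements, taken alternately from $A_j$ and $A_i$. Multiplying by these elements moves $o(g)$ only in the tree $\mathbf T_{ij}$, where each pair of factors performs two steps of the simple random walk. Thus $o(gh)=o(g)\gamma_1\cdots\gamma_{2k}$, with the $\gamma$'s independent and uniform in $S_p$. If $ghg^{-1}\in\Lambda$, it follows that $\phi(ghg^{-1})$ is conjugate to $\gamma_1\cdots\gamma_{2k}$.

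Let $V$ be a finite dimensional representation of $\SO$ whose character $\chi$ is non-negative. The formula for induced characters gives
\[
\Tr\big((P_jP_i)^k\,\big|\,\Ind_\Lambda^{\Gamma_{m,q}}V\big)\leq[\Gamma_{m,q}:\Lambda]\ \mathbb E\,\chi(\gamma_1\cdots\gamma_{2k}).
\]
Take $V=V_l^{\otimes4}$ and put $d=2l+1$. The trivial representation occurs $d$ times in $V$. The representation $V_l$ occurs at least $d^2/4$ times, since it occurs in $V_r\otimes V_{r'}$ whenever $l\leq r,r'\leq2l$. Let $\beta_l$ be the norm of $P_iP_j$ on $\Ind_\Lambda^{\Gamma_{m,q}}V_l$. The trace of $(P_jP_i)^k$ equals that of the positive operator $(P_jP_iP_j)^k$, so \eqref{LPS} yields
\[
\tfrac14d^2\beta_l^{2k}\leq[\Gamma_{m,q}:\Lambda]\,(d+d^4\lambda_p^{2k}).
\]
Choosing the least $k$ with $\lambda_p^{2k}\leq d^{-3}$, we get $\limsup_l\beta_l\leq\lambda_p^{1/3}<m^{-2}$. \qed

\section{Spectral gap rigidity}

This section establishes the special case of Theorem~\ref{B} from which the general case will follow.

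\begin{theorem}\label{rigid}
Let $n\geq5$. There is a graph product $\tG$ over $C_n$ of finite abelian groups $K_i$ which has a non-correctable asymptotic homomorphism. It can be chosen multiplicative on each $K_i$ and asymptotically multiplicative in the operator norm.
\end{theorem}

\subsection{The representations}
Put $m=4n-12$, and let $q,\Lambda_0,\phi$ be given by Theorem~\ref{lattice}. Let $G$ be the graph product over $C_n$ of
\[
A_1=\dots=A_{n-2}=\Z/q,\qquad A_{n-1}=\langle\alpha\rangle\cong\Z/2,\qquad A_n=\langle\alpha'\rangle\cong\Z/2.
\]
The kernel $G_0$ of the retraction $G\to A_{n-1}\times A_n$ is isomorphic to $\Gamma_{m,q}$. Its polygon is the union of four $n$-gons around a vertex. Writing exponents for conjugation, its vertex groups in cyclic order are
\[
A_1,\dots,A_{n-3},\ \ A_{n-2}^{\alpha},\dots,A_2^{\alpha},\ \ A_1^{\alpha\alpha'},\dots,A_{n-3}^{\alpha\alpha'},\ \ A_{n-2}^{\alpha'},\dots,A_2^{\alpha'}.
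\]
This list shows that every $G_{\lk(i)}$ contains two distant vertex groups of $G_0$. For a finite subgroup $A$, let $P_A$ be the average over $A$. We call a unitary representation of $G$ \emph{$\kappa$-transverse} if $\|P_AP_{A'}\|\leq\kappa$ for all distant vertex groups $A,A'$ of $G_0$.

For $J\subset\Z/n$, let $r_J:G\to G_J$ be the standard retraction. Choose a finite index normal subgroup $\Lambda_1$ of $G$ contained in $\Lambda_0$, and put
\[
\Lambda=\bigcap_Jr_J^{-1}(\Lambda_1),\qquad X=G/\Lambda.
\]
Since $r_Jr_{J'}=r_{J\cap J'}$, the retractions descend to the finite group $X$. The images $X_J$ of the groups $G_J$ therefore satisfy
\begin{equation}\label{inter}
X_J\cap X_{J'}=X_{J\cap J'}.
\end{equation}
Each $A_i$ embeds in $X$, because $\Lambda$ is torsion-free.

For a representation $V$ of $\SO$, let $\Ind V$ be the space of functions $f:G\to V$ with $f(\lambda g)=\phi(\lambda)f(g)$ for $\lambda\in\Lambda$. The group $G$ acts by right translation. As a representation of $G_0$, this is a sum of four copies of $\Ind_\Lambda^{G_0}V$, twisted by symmetries of $C_m$. By Theorem~\ref{lattice}(2), we can fix $l_0\geq1$ such that
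\begin{equation}\label{high}
\Ind V_l\text{ is $m^{-2}$-transverse for every }l>l_0.
\end{equation}
By Theorem~\ref{lattice}(1), Shapiro's isomorphism and \eqref{square}, there are $A_i$-invariant elements $b_i\in\Ind V_1^\R$ such that
\begin{equation}\label{F0}
\sum_ib_i=0\quad\text{and}\quad F_0:=\frac12\sum_{i<j}b_i\times b_j\ \notin\ \sum_i(\Ind V_1)^{A_i}.
\end{equation}

Let $\sigma=\sigma_s$ be the representation of $G$ on $\Ind V_s$, and put $M_s=\End(\Ind V_s)$. The algebra $\ell^\infty(X)$ acts on $\Ind V_s$ by multiplication. Let $p_x$, $x\in X$, be its minimal projections. Its commutant is
\[
\cD_s=\Ind(\End V_s)\cong\bigoplus_{l\leq2s}\Ind V_l.
\]
We write $T:\Ind V_l\to\cD_s$ for the map obtained by applying $T_s$ pointwise.

The finite dimensional algebra $N_i=\ell^\infty(X/X_{\lk(i)})\rtimes A_i$ does not depend on $s$, and we regard it as a subalgebra of $M_s$. The algebras $N_i$ and $N_{i+1}$ commute. Let
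\[
K_i=A_i\times\{\pm1\}^{X/X_{\st(i)}}\subset\mathcal U(N_i),
\]
and let $\tG\supset G$ be the graph product of the $K_i$ over $C_n$. Then $\sigma$ extends to $\tG$, and $\tG$ acts on $M_s$ by $\Ad\sigma$. From now on, $P_i$ is the average over $K_i$. A representation of $\tG$ is called $\kappa$-transverse if its restriction to $G$ is.

\begin{lemma}\label{gap}
The following hold:
\begin{enumerate}
\item A $\frac1m$-transverse representation of $\tG$ has no non-zero $G_{\lk(i)}$-invariant vectors, and all its cocycles are coboundaries.
\item For $l\geq1$, the space $\Ind V_l$ has no non-zero $G_{\lk(i)}$-invariant vectors.
\item There is $C>0$ such that $\|x-\tau(x)\|_2\leq C\sum_i\|Q_ix\|_2$ for all $s$ and all $x\in M_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first assertion holds because $G_{\lk(i)}$ contains two distant vertex groups of $G_0$. By Lemma~\ref{garland}(2), the first cohomology of $G_0$ vanishes, and hence so does that of $G$. We may thus assume that a given cocycle $c$ of $\tG$ vanishes on $G$. An element $g\in K_i$ commutes with $G_{\lk(i)}$. Hence $c(g)$ is $G_{\lk(i)}$-invariant, and so it is zero.

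(2) Let $f\neq0$ be an invariant vector. For $k\geq1$, let $f_k(g)$ be the harmonic part of degree $kl$ of the polynomial $f(g)^k$. Then $f_k\in\Ind V_{kl}$ is invariant. It is non-zero, because the irreducible polynomial $x_1^2+x_2^2+x_3^2$ divides no non-zero harmonic polynomial. For large $k$ this contradicts \eqref{high}.

(3) By \eqref{inter}, the algebras $\ell^\infty(X/X_{\st(i)})$ generate $\ell^\infty(X)$. Hence $\|x-E_{\cD_s}(x)\|_2\leq\sum_i\|Q_ix\|_2$. On the summands $\Ind V_l$ of $\cD_s$ with $l>l_0$, there is a uniform spectral gap by \eqref{high}. The finitely many other summands do not depend on $s$. By (2), their only $G$-invariant vectors are the scalars.
\end{proof}

\subsection{A finite dimensional family of perturbations}
Let $\cT$ be the real vector space of tuples $\theta=(e_i,y_i)_{i=1}^n$ in which $y_i\in N_i$ is skew-adjoint, $e_i\in\bigoplus_{l\leq l_0}\Ind V_l^\R$ is $A_i$-invariant, and $\sum_ie_i=0$. This space is finite dimensional and does not depend on $s$. Fix a norm $|\cdot|$ on it. For $\theta\in\cT$, define
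\begin{gather*}
g_i(\theta)=e^{Te_1}\cdots e^{Te_i},\qquad u_i(\theta)=g_i(\theta)e^{y_i},\\
\partial_i(\theta)=T(e_1+\dots+e_i)+y_i.
\end{gather*}
Then $u_i(\theta)=1+\partial_i(\theta)+O(|\theta|^2)$ in operator norm, uniformly in $s$. Put
\[
\sigma_s^\theta(g)=u_i(\theta)\sigma_s(g)u_i(\theta)^*\quad\text{for }g\in K_i.
\]
Since $Te_i$ commutes with $N_i$, we have
\[
\sigma_s^\theta(K_i)\subset g_iN_ig_i^*=g_{i-1}N_ig_{i-1}^*,\quad\text{where }g_0=1.
\]
It follows that
\begin{equation}\label{comm}
[\sigma_s^\theta(K_i),\sigma_s^\theta(K_{i+1})]=0\ \text{ for }i<n,\qquad[\sigma_s^\theta(K_n),\,g_n\sigma_s^\theta(K_1)g_n^*]=0.
\end{equation}
For small $\theta$, the Baker-Campbell-Hausdorff formula and \eqref{quant} give
\begin{equation}\label{BCH}
g_n(\theta)=1+\frac12\sum_{i<j}[Te_i,Te_j]+O(|\theta|^3/s)
\end{equation}
in operator norm. In particular, $\|g_n(\theta)-1\|\to0$ as $s\to\infty$. Extend $\sigma_s^\theta$ to $\tG$ by fixing a word for each group element. Then, for each small $\theta$, the sequence $(\sigma_s^\theta)_s$ is asymptotically multiplicative in operator norm.

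\subsection{Cohomology in the ultraproduct}
Let $s_k\to\infty$ and put $\cM=\prod_\omega M_{s_k}$. For $\theta\in\cT$, the tuple $c(\theta)=(Q_i\partial_i(\theta))_i$ is a cocycle in $L^2(\cM)$. Indeed, $Q_iQ_{i+1}$ annihilates $Te_{i+1}$, $y_i$ and $y_{i+1}$.

\begin{lemma}\label{flat}
Every cocycle in $L^2(\cM)$ with skew-adjoint entries is the sum of a coboundary and a cocycle $c(\theta)$ with $\theta\in\cT$.
\end{lemma}

\begin{proof}
The $Q_i$ commute with the adjoint operation. It therefore suffices to show that all cocycles lie in the complex span of the coboundaries and the $c(\theta)$.

For $h\in X$, put $\cL_h=\sum_xp_xL^2(\cM)p_{xh}$. These spaces form a finite orthogonal decomposition of $L^2(\cM)$. If $h\notin X_{\st(i)}$, then $P_i$ vanishes on $\cL_h$. If $h\in X_{\st(i)}$, then $h$ commutes with $A_i$, so $P_i$ preserves $\cL_h$. We can thus treat each $\cL_h$ separately.

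\emph{Case 1: $h=1$.} The space $\cL_1$ is $\tG$-invariant and contains $T(\bigoplus_{l\leq l_0}\Ind V_l)$. Cocycles in this subspace have the required form by Lemma~\ref{garland}(1). Its orthogonal complement in $\cL_1$ is $m^{-2}$-transverse by \eqref{high}. There all cocycles are coboundaries, by Lemma~\ref{gap}(1).

\emph{Case 2: $h\neq1$.} By \eqref{inter}, there is a smallest set $J$ with $h\in X_J$. Pick $j\in J$. Then $P_i$ vanishes on $\cL_h$ unless $i\in\st(j)$. Apply Lemma~\ref{garland}(1), numbering the cycle so that it begins at $j-1$. We get $e_{j-1}+e_j+e_{j+1}=0$, and the other $e_i$ vanish. Modulo a coboundary, the cocycle has a single non-zero entry, in position $j$, equal to
\[
y=Q_je_{j-1}=-Q_je_{j+1}.
\]
It remains to show that $y\in N_j$.

The vector $y$ is fixed by $P_{j-1}$ and $P_{j+1}$. Since $n\geq5$, we have $\st(j-1)\cap\st(j+1)=\{j\}$. So if $y\neq0$, then $h\in A_j$ by \eqref{inter}. In that case $y\sigma(h)^*$ is a $G_{\lk(j)}$-invariant vector of $\cL_1$. By parts (1) and (2) of Lemma~\ref{gap}, it lies in $\Ind V_0=\ell^\infty(X)$, and hence in $\ell^\infty(X/X_{\lk(j)})$. Thus $y\in N_j$.
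\end{proof}

A perturbation which is small in $\|\cdot\|_2$ can be large on a subspace of small relative dimension. The next lemma controls this effect, which $L^2(\cM)$ does not detect.

Put $d_k=\dim\Ind V_{s_k}$. Let $\rho_k:\tG\to\mathrm U(D_k)$ be homomorphisms with $D_k/d_k\to1$. Let $v_k:\C^{D_k}\to\Ind V_{s_k}$ be co-isometries such that $\|\sigma_{s_k}(g)v_k-v_k\rho_k(g)\|_2\to0$ for all $g\in\tG$. Let $\cH$ be the Hilbert space ultraproduct of the spaces $\Hom(\C^{D_k},\Ind V_{s_k})$, with the action
\[
g\cdot\xi=\sigma(g)\xi\rho(g)^*.
\]
The vector $v=(v_k)$ is invariant, and $x\mapsto xv$ is an equivariant isometry of $L^2(\cM)$ into $\cH$.

\begin{lemma}\label{singular}
Every cocycle in $\cH\ominus L^2(\cM)v$ is a coboundary.
\end{lemma}

\begin{proof}
By Lemma~\ref{gap}(1), it is enough to show that this representation is $\frac1m$-transverse. Let $A,A'$ be distant vertex groups of $G_0$. Let $\xi,\xi'\in\cH\ominus L^2(\cM)v$ be unit vectors fixed by $A$ and $A'$, respectively. By averaging, we can choose representatives which are fixed for each $k$. We omit the index $k$.

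Since $D_k/d_k\to1$, every sequence bounded in operator norm belongs to $L^2(\cM)v$. Pairing $\xi$ with the partial isometry in its polar decomposition shows that $\lim_\omega\tau(|\xi^*|)=0$. Put
\[
f=E_{\cD_s}(\xi\xi^*)^{1/2}=\sum_{x\in X}|(p_x\xi)^*|,
\]
and define $f'$ from $\xi'$ in the same way. Then $f\in\cD_s$ is $A$-invariant, $\|f\|_2=\|\xi\|_2$, and $\tau(f)\leq|X|\,\tau(|\xi^*|)\to0$. By the last remark of Section~\ref{ssquant}, the components of $f$ in $\Ind V_l$ with $l\leq l_0$ tend to $0$. Therefore \eqref{high} gives $\lim_\omega\tau(ff')\leq m^{-2}$.

For matrices $a,b$ of the same size we have
\[
|\Tr(ab^*)|^2\leq\Tr(|a^*||b^*|)\Tr(|a||b|).
\]
To see this, write $a=|a^*|^{1/2}u|a|^{1/2}$ with $u$ a partial isometry, do the same for $b$, and use the Cauchy-Schwarz inequality. Applying this to $p_x\xi$ and $p_x\xi'$ and summing over $x$, we obtain
\[
|\langle\xi,\xi'\rangle|^2\leq\tau(ff')\,\|\xi\|_2\|\xi'\|_2.
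\]
In the limit, $|\langle\xi,\xi'\rangle|\leq1/m$.
\end{proof}

\subsection{Proof of Theorem~\ref{rigid}}
Let $\theta_0=(b_i,0)_i\in\cT$, with $b_i$ as in \eqref{F0}. Suppose, for a contradiction, that $(\sigma_s^{t\theta_0})_s$ is correctable for all small $t>0$. Then we can choose $t_k\downarrow0$, $s_k\to\infty$, homomorphisms $\rho_k:\tG\to\mathrm U(D_k)$ with $D_k/d_k\to1$, and co-isometries $v_k$ such that
\begin{equation}\label{close}
\|\sigma_{s_k}^{t_k\theta_0}(g)v_k-v_k\rho_k(g)\|_2=o(t_k)\quad\text{for }g\in K_1\cup\dots\cup K_n.
\end{equation}
Define $\cM$ and $\cH$ as above. Let $\cS\subset\cT$ be a linear complement of the subspace of those $\theta$ for which $c(\theta)$ is a coboundary in $L^2(\cM)$. From now on, limits are taken along $\omega$, and we often omit $k$.

On $\Hom(\C^{D_k},\Ind V_{s_k})$, put $Q_i^\theta=u_i(\theta)Q_iu_i(\theta)^*$, where $u_i(\theta)$ acts by left multiplication. Thus $1-Q_i^\theta$ is the average of the maps $\xi\mapsto\sigma^\theta(g)\xi\rho(g)^*$ over $g\in K_i$. Choose $(\theta_k,\xi_k)$ minimizing
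\[
\mathcal E(\theta,\xi)=\sum_i\|Q_i^\theta\xi\|_2^2
\]
among all unit vectors $\xi$ and all $\theta=t_k(\theta_0+\eta)$ with $\eta\in\cS$ and $|\eta|\leq1$. Write $\theta_k=t_k(\theta_0+\eta_k)$, and let $\delta_k^2$ be the minimum. By \eqref{close}, we have $\delta_k=o(t_k)$.

\smallskip
\textbf{Claim 1.} There are co-isometries $w_k$ with $\|\xi_k-w_k\|_2=O(\delta_k)$.

\emph{Proof of Claim 1.} The Araki-Yamagami inequality \cite{AY81} states that $\||a^*|-|b^*|\|_2\leq\sqrt2\|a-b\|_2$. It shows that $|\xi^*|$ commutes with each $\sigma^{\theta_k}(K_i)$ up to $O(\delta)$. The inequality in Lemma~\ref{gap}(3) survives small perturbations of $\sigma$ in operator norm, with a larger constant. Hence $|\xi^*|$ is within $O(\delta)$ of a scalar. As $|\xi^*|$ is positive and $\|\xi\|_2=1$, we get $\||\xi^*|-1\|_2=O(\delta)$. Now write $\xi=|\xi^*|w$ with $w$ a co-isometry. \hfill$\square$

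\smallskip
\textbf{Claim 2.} We have $\eta_k\to0$. Moreover, after multiplying $\xi_k$ and $w_k$ by scalars of modulus one, $\|w_k-v_k\|_2\to0$.

\emph{Proof of Claim 2.} Put $z=wv^*\in M_{s_k}$. Then $\|z\|_2\to1$, because $D_k/d_k\to1$. By \eqref{close} and Claim~1,
\begin{equation}\label{zint}
\|\sigma^{\theta_k}(g)z-z\sigma^{t\theta_0}(g)\|_2=o(t)\quad\text{for }g\in K_1\cup\dots\cup K_n.
\end{equation}
In particular $\|Q_iz\|_2=O(t)$, so $\|z-\tau(z)\|_2=O(t)$ by Lemma~\ref{gap}(3). Choose the scalars so that $\tau(z)\geq0$. Then $\tau(z)\to1$, which gives $\|w-v\|_2\to0$.

Write $z=\tau(z)(1+t\zeta)$ with $\|\zeta\|_2=O(1)$. By \eqref{zint}, the element
\[
u_i(\theta_k)^*(1+t\zeta)u_i(t\theta_0)=1+t\big(\zeta-\partial_i(\eta_k)\big)+O(t^2)
\]
commutes with $\sigma(K_i)$ up to $o(t)$, all errors being measured in $\|\cdot\|_2$. Let $\eta=\lim\eta_k\in\cS$. Then $c(\eta)=(Q_i\zeta)_i$ in the Hilbert space ultraproduct of the spaces $L^2(M_{s_k})$. Projecting onto the invariant subspace $L^2(\cM)$, we see that $c(\eta)$ is a coboundary there. By the choice of $\cS$, we get $\eta=0$. \hfill$\square$

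\smallskip
Thus $(\xi_k)=(w_k)=v$ in $\cH$. Put $\eps_k=t_k^2/s_k$. By Claim~2, \eqref{quant} and \eqref{BCH},
\begin{equation}\label{defect}
g_n(\theta_k)=1+\eps_kTF_0+o(\eps_k)\quad\text{in operator norm.}
\end{equation}
Let $r_k=\max\{\delta_k,\eps_k\}$ and $\beta=\lim\eps_k/r_k$, and define
\[
c_i=(r_k^{-1}Q_i^{\theta_k}\xi_k)_k\in\cH\quad\text{for }1\leq i\leq n.
\]
Since $\|Q_i^{\theta_k}-Q_i\|\to0$, we have $c_i\in Q_i\cH$.

\smallskip
\textbf{Claim 3.} We have $\beta=0$, and $c=(c_i)$ is a cocycle with $\sum_i\|c_i\|^2=1$.

\emph{Proof of Claim 3.} Put $Q_{n+1}^{\theta_k}=g_nQ_1^{\theta_k}g_n^*$, and define $c_{n+1}$ by the same formula as the other $c_i$. By \eqref{comm}, the projections $Q_i^{\theta_k}$ and $Q_{i+1}^{\theta_k}$ commute for $1\leq i\leq n$. Hence $Q_{i+1}c_i=Q_ic_{i+1}$ for these $i$. By \eqref{defect},
\[
c_{n+1}=c_1-Q_1\big(\beta(TF_0)v\big).
\]
Lemma~\ref{garland}(1) now gives $\beta(TF_0)v\in\sum_iP_i\cH$. Projecting onto the invariant subspace $T(\Ind V_1)v$, we find that $\beta F_0\in\sum_i(\Ind V_1)^{A_i}$. So $\beta=0$ by \eqref{F0}. Consequently $c_{n+1}=c_1$, and $r_k=\delta_k>0$ for $\omega$-almost all $k$. \hfill$\square$

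\smallskip
We finish by using minimality to show that $c=0$. The vector $\xi_k$ is an eigenvector of $\sum_iQ_i^{\theta_k}$ with eigenvalue $\delta_k^2$. Therefore $\sum_ic_i=0$, so $c$ is orthogonal to all coboundaries. By Lemma~\ref{singular}, we get $c_i=x_iv$ for a cocycle $x=(x_i)$ in $L^2(\cM)$ with $\sum_ix_i=0$.

Next we check that the $x_i$ are skew-adjoint. For $g\in K_i$, the co-isometry $w_g=\sigma^{\theta_k}(g)w\rho(g)^*$ is within $O(\delta)$ of $w$. For any self-adjoint contraction $h\in M_{s_k}$, we have
\[
2\operatorname{Re}\langle w-w_g,hw\rangle=\tau\big(h(w-w_g)(w-w_g)^*\big)=O(\delta^2).
\]
Average over $g$ and divide by $\delta$. By Claim~1, $\zeta'=(\delta_k^{-1}(\xi_k-w_k))_k$ is a vector of $\cH$, and we obtain
\[
\operatorname{Re}\langle c_i-Q_i\zeta',hv\rangle=0\quad\text{for all self-adjoint }h\in\cM.
\]
Hence the self-adjoint part of $x$ is a coboundary. Its entries have sum zero, so it vanishes.

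By Lemma~\ref{flat}, there is $\eta\in\cS$ such that $x-c(\eta)$ is a coboundary. By Claim~2, $|\eta_k|<1$ for $\omega$-almost all $k$. So the derivative of $\theta\mapsto\mathcal E(\theta,\xi_k)$ at $\theta_k$ in the direction $\eta$ is zero. The corresponding derivative of $u_i(\theta)^*$ is $-\partial_i(\eta)+O(t_k)$ in operator norm. Thus
\[
\operatorname{Re}\sum_i\big\langle Q_i\big(u_i(\theta_k)^*\xi_k\big),\big(\partial_i(\eta)+O(t_k)\big)\xi_k\big\rangle=0.
\]
Dividing by $\delta_k$ and passing to the limit gives $\operatorname{Re}\langle x,c(\eta)\rangle=0$. Since $x$ is also orthogonal to the coboundary $x-c(\eta)$, we conclude that $x=0$. This contradicts Claim~3. \qed

\section{Proofs of the main results}

\subsection{Proof of Theorem~\ref{B}}
We first show how to change the vertex groups.

\begin{lemma}\label{transfer}
Let $K$ and $\Gamma$ be graph products over the same finite graph. Assume that the vertex groups $K_v$ are finite abelian, and that each $\Gamma_v$ is countable with abelianization of order at least $|K_v|$. If $\Gamma$ is flexibly HS-stable, then so is $K$.
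\end{lemma}

\begin{proof}
Let $(\varphi_k)$ be an asymptotic homomorphism of $K$. Finite abelian groups are HS-stable, so we may assume that $\varphi_k$ is multiplicative on each $K_v$. A choice of $|K_v|$ distinct characters of $\Gamma_v$ gives a surjective $*$-homomorphism $\C\Gamma_v\to\C K_v$. Composing with $\varphi_k$, we obtain representations of the groups $\Gamma_v$ which asymptotically commute along the edges. They define an asymptotic homomorphism $(\psi_k)$ of $\Gamma$.

Suppose that $(\rho_k)$ corrects $(\psi_k)$. Let $e_1,\dots,e_r$ be the minimal projections of $\C K_v$, and let $h_v\in\C\Gamma_v$ be a self-adjoint preimage of $\sum_jje_j$. Partition $\R$ into $r$ intervals, the $j$-th of which contains $j$ in its interior. The corresponding spectral projections of $\rho_k(h_v)$ are within $o(1)$ of $\varphi_k(e_j)\oplus0$ in $\|\cdot\|_2$. They define a representation of $K_v$ inside $\rho_k(\Gamma_v)''$. These representations commute along the edges, and so they correct $(\varphi_k)$.
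\end{proof}

To prove Theorem~\ref{B}, take $q_n=\max_i|K_i|$, with $K_i$ as in Theorem~\ref{rigid}. Let $(\varphi_k)$ be the asymptotic homomorphism given by that theorem. The proof of Lemma~\ref{transfer} shows that the resulting sequence $(\psi_k)$ is not correctable. It is asymptotically multiplicative in operator norm, because $(\varphi_k)$ is. \qed

\subsection{Proofs of Theorem~\ref{A} and Corollaries~\ref{C} and~\ref{D}}
For the positive direction we use an extension of \cite[Proposition~C]{IS19}. For abelian algebras, compare \cite{Sp26}.

\begin{lemma}\label{chordal}
Let $\cG$ be a finite chordal graph. Let $(P_v)_{v\in\cG}$ be separable amenable von Neumann subalgebras of a tracial ultraproduct $\prod_\omega M_k$ which commute along the edges. Then there are von Neumann subalgebras $P_{v,k}\subset M_k$ which commute along the edges and satisfy $P_v\subset\prod_\omega P_{v,k}$.
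\end{lemma}

\begin{proof}
By Connes' theorem \cite{Co76}, each $P_v$ is generated by an increasing sequence of finite dimensional subalgebras. The diagonal argument in the proof of \cite[Proposition~C]{IS19} thus reduces us to the case where all $P_v$ are finite dimensional.

By \cite{Di61}, we can order the vertices so that the earlier neighbors of any vertex are pairwise adjacent. We construct $P_{v,k}$ inductively, with $\prod_\omega P_{v,k}=P_v$. Let $R_k$ be generated by the algebras $P_{w,k}$, where $w$ ranges over the earlier neighbors of $v$. These algebras commute, so the expectation onto $R_k'\cap M_k$ is the product of the expectations onto their relative commutants. It follows that $P_v\subset\prod_\omega(R_k'\cap M_k)$. Lift the matrix units of $P_v$ to $R_k'\cap M_k$, and let $P_{v,k}$ be the unital algebra that the lifts generate.
\end{proof}

Theorem~\ref{A} is the case $\Gamma_v=\Z$ of Corollary~\ref{C}, so we prove the latter. Let $\Gamma$ be the graph product of the groups $\Gamma_v$.

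Assume that $\cG$ is chordal, and let $\varphi:\Gamma\to\mathcal U(\prod_\omega M_k)$ be a homomorphism. Apply Lemma~\ref{chordal} to $P_v=\varphi(\Gamma_v)''$. Since $\Gamma_v$ is W$^*$-tracially stable, $\varphi|_{\Gamma_v}$ lifts to homomorphisms into $\mathcal U(P_{v,k})$. Together these lift $\varphi$. This proves (1)$\Rightarrow$(2). The implications (2)$\Rightarrow$(3)$\Rightarrow$(4) hold for every countable group.

Assume now that $\cG$ is not chordal. Then $\Gamma$ retracts onto the graph product over an induced cycle $C_n$ with $n\geq4$. If $n\geq5$, this retract is not flexibly HS-stable by Theorem~\ref{B}.

Let $n=4$, and suppose that the retract is flexibly HS-stable. By Lemma~\ref{transfer}, so is the group $H_q=(\Z/q*\Z/q)\times(\Z/q*\Z/q)$, for every $q$. For $\alpha\in[0,1]$, put $f_\alpha(e^{2\pi\mathrm ix})=e^{2\pi\mathrm i\lfloor qx+\alpha\rfloor/q}$. Then
\[
|f_\alpha(z)-z|\leq2\pi/q\quad\text{and}\quad\int_0^1|f_\alpha(z)-f_\alpha(z')|^2\,d\alpha\leq C|z-z'|.
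\]
Hence $\int_0^1\|[f_\alpha(u),u']\|_2^2\,d\alpha\leq C\|[u,u']\|_2$ for all unitary matrices $u,u'$. Rounding the four generators one at a time, we see that any asymptotic homomorphism of $\bF_2\times\bF_2$ lies within $2\pi/q$, on the generators, of an asymptotic homomorphism of $H_q$. A diagonal argument then shows that $\bF_2\times\bF_2$ is flexibly HS-stable. This contradicts \cite{Io21} and proves (4)$\Rightarrow$(1).

Finally, consider Corollary~\ref{D}. Chordal graphs have the stated lifting property by Lemma~\ref{chordal}. Conversely, assume the lifting property, and take a homomorphism from $A(\cG)$ into the unitary group of a matrix ultraproduct. Apply the property to the abelian algebras generated by the images of the standard generators. The image of the generator at $v$ then lifts to unitaries of the algebras $P_{v,k}$, so the homomorphism lifts. Thus $A(\cG)$ is HS-stable, and $\cG$ is chordal by Theorem~\ref{A}. \qed

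\end{document}
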